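\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\U}{{\cal U}}
\newcommand{\one}{{\bf 1}}
\newcommand{\pa}{\partial}
\newcommand{\no}{\noindent}
\def\eps{\varepsilon}
\def\ha{\widehat}
\def\sem{\setminus}
\def\lin{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\ext}{ext}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

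\begin{document}
\title{\bf Nested Ensembles of SLE$_\kappa$ Loops for $\kappa\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every $\kappa\in(0,2]$, the SLE$_\kappa$ loop measure is proportional to the intensity of a M\"obius invariant random family of non-crossing loops on the sphere, and that this family has a two-sided conformal Markov property. Earlier constructions of such families use conformal loop ensembles and require $\kappa>2$. For $\kappa<2$ our family is built from random Apollonian packings with SLE$_\kappa$ boundaries. We also prove that, for $\kappa\in(0,4)$, the conformally invariant growth by SLE$_\kappa(\kappa-2)$ chords is reversible with respect to the SLE$_\kappa$ loop measure. The main tool is a commutation relation in an annulus between this growth and the insertion of an SLE loop.
\end{abstract}

\section{Introduction}
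For $\kappa\in(0,4]$, the SLE$_\kappa$ loop measure $\mu$ is a M\"obius invariant $\sigma$-finite measure on Jordan curves in the Riemann sphere $\ha\C$. It satisfies conformal restriction with central charge
$$c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa}.$$
Kontsevich and Suhov (\cite{KS}) conjectured that such a measure exists and is unique for each $c\le 1$. It was constructed in \cite{Wer} for $\kappa=8/3$, in \cite{KW} for $\kappa\in(8/3,4]$, in \cite{BD} for $\kappa=2$, and in \cite{loop} in general. Uniqueness was proved in \cite{BJ}.

For $\kappa\in(8/3,4]$, the measure $\mu$ describes one member of a random family of loops. Kemppainen and Werner (\cite{KW}) showed that the nested conformal loop ensemble CLE$_\kappa$ on the sphere is M\"obius invariant, and they obtained $\mu$ as its intensity. It is natural to ask whether a similar family exists for smaller $\kappa$. The axioms of Sheffield and Werner (\cite{SW}) exclude $\kappa\le 8/3$. For $\kappa\in(2,4)$, SLE$_\kappa$ loops still arise as boundaries of the loops of CLE$_{16/\kappa}$ (\cite{ACSW}), which is also M\"obius invariant (\cite{GMQ}). For $\kappa\le 2$, i.e., $c\le -2$, neither source is available. Cai's extension of loop-soup clusters to negative central charge (\cite{Cai}) does not exist for $c<-2$. As far as we know, no such family has been constructed for any $\kappa\le 2$. Our main theorem covers this whole range.

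\begin{Theorem}\label{Main}
Let $\kappa\in(0,2]$. There are random countable families of non-crossing Jordan curves, $\Gamma$ in $\ha\C$ and $\Gamma_D$ in $\lin D$ for each Jordan domain $D$, such that the following hold.
\begin{enumerate}[(i)]
\item The law of $\Gamma$ is invariant under all M\"obius transformations. If $f$ maps $D$ conformally onto $D'$, then $f(\Gamma_D)$ has the law of $\Gamma_{D'}$.
\item There is $N\in(0,\infty)$ such that, for every measurable $\Phi\ge 0$,
\begin{equation}\label{Palm}
\EE\sum_{\gamma\in\Gamma}\Phi(\gamma,\Gamma\sem\{\gamma\})=\frac 1N\int\EE\big[\Phi(\gamma,\Gamma_{D_1}\cup\Gamma_{D_2})\big]\,\mu(d\gamma).
\end{equation}
Here $D_1,D_2$ are the components of $\ha\C\sem\gamma$, and $\Gamma_{D_1},\Gamma_{D_2}$ are independent.
\end{enumerate}
\end{Theorem}

So $\Gamma$ has intensity $\mu/N$, and given one of its loops, the two sides are independent and conformally invariant. Two loops of $\Gamma$ may share arcs, so the theorem is consistent with \cite{SW}. We make no claim of uniqueness.

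The construction starts from a growth process. Choose two boundary points of a domain with the M\"obius invariant intensity $du\,dv/(u-v)^2$, join them by an SLE$_\kappa(\kappa-2)$ curve, and remove the part on the side of the force point. Cuts that would remove the origin are ignored. Doing this in Poissonian fashion gives a decreasing family of domains, which we call the chord growth.

\begin{Theorem}\label{Rev}
Let $\kappa\in(0,4)$. The restriction of $\mu$ to the loops that separate $0$ from $\infty$ is invariant under the chord growth. If $(\gamma_t)_{t\in\R}$ are the boundaries in the stationary process, then $(1/\gamma_{-t})$ and $(\gamma_t)$ have the same finite-dimensional distributions.
\end{Theorem}

Here is the idea of the proofs. Let $K_f$ be the kernel that inserts an SLE loop in a domain, weighted by a function $f$ of the modulus of the annulus between the loop and the boundary. These kernels are reversible, and they commute with each other. We show that the generator $G$ of the chord growth satisfies $GK_f=K_{Lf}$ for a new function $Lf$. Since $K_f$ is invertible on polynomials in the Taylor coefficients of the uniformizing map, $G$ is reversible too.

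To obtain Theorem \ref{Main}, we must also put loops in the removed parts. When $\kappa=2$, the two sides of a chord play the same role, and we let both continue to grow. When $\kappa<2$, a removed part has two corners with the negative scaling exponent $(\kappa-2)/(2\kappa)$. Because of this sign, there is a natural probability law for a loop inscribed in a triangle with three such corners. Iterating it gives a random Apollonian packing. We prove that the packing has the same law when seen from any of its cells, and we use it as the jump of a branching growth process.

Several ingredients come from earlier work. The measure on SLE$_\kappa(\kappa-2)$ chords, the idea of testing a random domain with it, and the invertibility of random compositions are due to Xie (\cite{Xie}), who used them to prove the uniqueness of generalized restriction measures. Taylor coefficients were used to identify loop measures in \cite{BJ}. Commutation relations for SLE were introduced by Dub\'edat (\cite{Comm}), and Zhan (\cite{whole}) used them in an annulus to prove the reversibility of whole-plane SLE. Conformally invariant Poissonian explorations appear in \cite{SW} and \cite{WW}. The tree of loops in Section \ref{Ensemble} is an analogue on the sphere of the Markovian triangulation of Curien and Werner (\cite{CW}).

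The paper is organized as follows. Section \ref{Prelim} collects notation and properties of loops and chords. Theorem \ref{Rev} is proved in Section \ref{Growth}. The packings are constructed in Section \ref{Packing}, and Theorem \ref{Main} is proved in Section \ref{Ensemble}.

\section{Preliminary}\label{Prelim}
\subsection{Symbols}
We write $\D$, $\TT$ and $\HH$ for the unit disc, the unit circle and the upper half-plane. Boundary points of simply connected domains are prime ends. A hull in $D$ is a relatively closed set $A$ such that $D\sem A$ is simply connected. The conformal radius is $\CR(z;D)$, and $\modd(K,K')$ is the modulus of the annulus between $K$ and $K'$. A loop is a Jordan curve. If $\gamma$ separates $0$ from $\infty$, its two sides are $\intt\gamma\ni 0$ and $\ext\gamma\ni\infty$. The constant $C$ may change from line to line.

Let $S$ be a boundary arc of a simply connected domain $P$, and let $\pa P$ be analytic near $x\in S$. If $\psi$ maps $P$ conformally onto $\HH$ and $S$ onto $(0,\infty)$, we set
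$$Y(P;x)=|\psi'(x)|/\psi(x).$$
The arc $S$ will be clear from the context, and at $x=\infty$ we use the coordinate $-1/z$. We have $Y(P;x)=|f'(x)|Y(f(P);f(x))$ for conformal $f$. By reflection, Schwarz's lemma and Koebe's theorem, $Y$ increases when $P$ and $S$ decrease, and $Y(P;x)\le C/\dist(x,\pa P\sem S)$ if $P\subset\D$ and $S\subset\TT$.

We use two standard facts about measures. First, suppose a measure is invariant under dilations, and $r>0$ is a function that is homogeneous of degree one. The restriction of the measure to $\{1\le r<e\}$, viewed modulo dilations, does not depend on $r$. We call it the measure {\it per unit scale}. Second, consider a $\sigma$-finite measure on pairs $(P,\tau)$, where $\tau$ ranges over a countable set of roots of $P$. Suppose it is invariant under a countable group that changes only the root and is transitive on the roots. Weight it by any $w\ge 0$ with $\sum_\tau w(P,\tau)=1$, and forget $\tau$. The result does not depend on $w$, and summing it over the roots gives back the original measure. We call this {\it unrooting}.

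\subsection{The SLE loop measure}
Let $m_D(K_1,\dots,K_n)$ be the integral of $(k-1)^+$ under the Brownian loop measure in $D$ (\cite{LW}), where $k$ is the number of sets $K_j$ that the Brownian loop hits. Let $m^*(K_1,K_2)$ be the normalized version of $m_{\ha\C}(K_1,K_2)$ defined in \cite{FL}. It is finite for disjoint continua, and it is M\"obius invariant. For a simply or doubly connected domain $D$, let
$$\mu_D(d\gamma)=\one_{\{\gamma\subset D\}}e^{\frac c2m^*(\gamma,\ha\C\sem D)}\mu(d\gamma).$$
For $D'\subset D$ we then have $\mu_{D'}=\one_{\{\gamma\subset D'\}}e^{\frac c2m_D(\gamma,D\sem D')}\mu_D$. Let $\mu^0$ be the restriction of $\mu$ to the loops that separate $0$ from $\infty$.

We need three facts (\cite{loop}; see also \cite{ACSW}): $\mu$ is M\"obius invariant; the family $(\mu_D)$ is conformally invariant; and $\mu^0$ has finite positive mass per unit scale. The formulas of \cite{loop} have $c$ in place of $c/2$, which corresponds to another normalization of the Brownian loop measure.

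Let $\mu^\sharp$ be the measure on Jordan domains obtained by counting both sides of each loop under $\mu$. For a Jordan domain $D$ we write $D^*=\ha\C\sem\lin D$.

\subsection{The chord measure}
From now on $\kappa\in(0,4)$ and $a=(\kappa-2)/(2\kappa)$. For $u\ne v\in\TT$, let $P^{u,v}$ be the law of SLE$_\kappa(\kappa-2)$ in $\D$ from $u$ to $v$, with the force point next to $u$ on the counterclockwise arc from $u$ to $v$. We call this arc the {\it base}, and the other arc $I_\eta$ the {\it shared arc}. The curve $\eta$ is simple, and it meets $\TT$ only at $u$ and $v$. It cuts $\D$ into the {\it bigon} $B_\eta$, which is bounded by the base, and the {\it cell} $F_\eta$. Set
$$\nu=\iint P^{u,v}\,\frac{|du|\,|dv|}{|u-v|^2}.$$
This measure is invariant under the automorphisms of $\D$. So it defines a measure $\nu_D$ in every simply connected domain $D$.

\begin{Lemma}\label{restr}
Let $A$ be a hull in $D$. Consider the chords that, together with their endpoints, stay away from $A$.
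\begin{enumerate}[(i)]
\item On $\{A\subset F_\eta\}$ we have $\nu_{D\sem A}=e^{\frac c2m_D(\eta,A)}\nu_D$.
\item On $\{A\subset B_\eta\}$ we have $\nu_{D\sem A}=q^ae^{\frac c2m_D(\eta,A)}\nu_D$. Here $q$ is the probability that a Brownian excursion in $B_\eta$ between the endpoints of $\eta$ avoids $A$.
\end{enumerate}
\end{Lemma}
{\bf Proof.} Part (i) is the restriction property of SLE$_\kappa(\rho)$ (\cite{Dub}), in the form given in the proof of \cite[Lemma 3.2]{Xie}.

For (ii), let $\eta$ run from $0$ to $\infty$ in $\HH$, with the force point and $A$ on its left. Let $g_t$, $W_t$ and $V_t$ be the Loewner maps, the driving function and the force point. Let $h_t$ map $\HH\sem g_t(A)$ onto $\HH$ with $h_t(z)-z\to 0$ at $\infty$. By the It\^o computation in \cite{Dub}, which does not depend on the side of $A$,
$$M_t=h_t'(W_t)^{\frac{6-\kappa}{2\kappa}}\,h_t'(V_t)^a\Big(\frac{h_t(W_t)-h_t(V_t)}{W_t-V_t}\Big)^{\frac{\kappa-2}\kappa}e^{\frac c2m_\HH(\eta[0,t],A)}$$
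is a local martingale, and weighting by $M$ gives SLE$_\kappa(\kappa-2)$ in $\HH\sem A$. We have $M_0=h_0'(0)$, which is the ratio of the endpoint densities of $\nu_{\HH\sem A}$ and $\nu_\HH$. Under both laws the curve is transient. So it suffices to show that, for every transient simple curve avoiding $A$, $M_t\to q^ae^{\frac c2m_\HH(\eta,A)}$ along the hitting times $t$ of the circles $\{|z|=R\}$, as $R\to\infty$.

There is $r_0$ such that each circle of radius in $(r_0,R)$ contains a crosscut of $\HH\sem\eta[0,t]$ separating $A$ and $0^-$ from the tip and $\infty$. Hence $g_t(A)$ lies within distance $o(W_t-V_t)$ of $V_t$. The first and third factors of $M_t$ therefore tend to $1$. Finally, $h_t'(V_t)$ is the probability that an excursion from $0^-$ to $\infty$ in $\HH\sem\eta[0,t]$ avoids $A$. It tends to $q$ by Carath\'eodory convergence. $\Box$

\vskip 3mm
Fix $s$ with $1<s<\min\{2,8/\kappa-1\}$. For $z\in\D$, let $\delta_z(\eta)=\log(\CR(z;\D)/\CR(z;\D\sem\eta))$.

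\begin{Lemma}\label{est}
The following hold under $P^{u,v}$, with constants that depend only on $\kappa$ and $s$.
\begin{enumerate}[(i)]
\item $\PP[\diam\eta>r]\le C(|u-v|/r)^s$. If $x\in\TT$ is at distance at least $r$ from $u$ and $v$, then $\PP[\dist(x,\eta)<tr]\le Ct^s$.
\item If $x$ is in the base, then $Y(B_\eta;x)=Z\,\frac{|u-v|}{|u-x||v-x|}$, where $Z\ge 1$ has a fixed law with finite mean.
\item If $\kappa\le 2$, then $\delta_z(\eta)$ has an exponential tail, uniformly in $z,u,v$.
\end{enumerate}
\end{Lemma}
{\bf Proof.} Consider SLE$_\kappa(\rho_-;\rho_+)$ in $\HH$ from $0$ to $\infty$, and let $\psi$ map the domain on its right onto $\HH$, fixing $0,1,\infty$. By \cite[Theorem 1.1]{AHS}, $\EE[\psi'(1)^\lambda]<\infty$ for $\lambda<(\rho_++2)(\rho_++4-\kappa/2)/\kappa$. In our case this bound equals $8/\kappa-1$ on the side of the cell and $2+\kappa/2$ on the side of the bigon. This gives (ii). By Koebe's theorem, $\psi'(1)\ge 1/\dist(1,\eta)$. So Markov's inequality and a M\"obius map give (i).

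For (iii), note that $\delta_z(\eta)$ is the lifetime of $\eta$ in the radial parametrization toward $z$. By \cite{SchW}, $\eta$ is then a radial SLE$_\kappa(\kappa-2,-4)$, whose second force point is $v$. Let $\alpha$ be the angle from the driving point to the image of $v$. Let $\beta$ be the angle, in the other direction, from the driving point to the first force point. Then $\alpha+\beta\le 2\pi$, the process ends when $\alpha\in\{0,2\pi\}$, and
$$d\alpha=\Big(-\cot\frac\alpha2+\frac{2-\kappa}2\cot\frac\beta2\Big)dt-\sqrt\kappa\,dB,\qquad d\beta=\Big(2\cot\frac\alpha2+\frac\kappa2\cot\frac\beta2\Big)dt+\sqrt\kappa\,dB.$$
The bounded process $\kappa\alpha-(2-\kappa)\beta$ has differential $(\kappa-4)\cot(\alpha/2)dt-2\sqrt\kappa\,dB$. Its drift is negative while $\alpha<\pi$. So $\alpha$ leaves $(0,\pi)$ within unit time with probability bounded below. Since $\cot(\beta/2)\ge-\cot(\alpha/2)$, the drift of $\alpha$ is at least $-2$ while $\alpha\ge\pi/2$. So from $[\pi,2\pi)$, $\alpha$ reaches $2\pi$ within unit time with probability bounded below. Iterating these two bounds proves (iii). $\Box$

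\subsection{Random compositions}
A simply connected domain $D\ni 0$ is identified with the conformal map $\phi:\D\to D$ such that $\phi(0)=0$ and $\phi'(0)>0$. Let $\U$ be the set of such maps with image in $\D$. For $\psi\in\U$, put $\delta(\psi)=-\log\psi'(0)$.

Let $V$ be the space of homogeneous polynomials of some fixed degree in a fixed finite number of initial Taylor coefficients of $\phi$ and their conjugates. A finite signed measure $P$ on $\U$ acts on functions by $Pv(\phi)=\int v(\phi\circ\psi)P(d\psi)$. The next lemma is taken from \cite[Section 2]{Xie}.

\begin{Lemma}\label{tri}
$P$ maps $V$ into $V$. If $P$ is positive and nonzero, this map is bijective.
\end{Lemma}
{\bf Proof.} The $j$-th coefficient of $\phi\circ\psi$ is $\psi'(0)^j$ times that of $\phi$, plus a linear combination of the lower coefficients of $\phi$ with bounded weights. Order the monomials by the sum of their indices. Then $P$ is triangular, and its diagonal is positive if $P$ is. $\Box$

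\section{Reversibility of the Chord Growth}\label{Growth}
In this section we prove Theorem \ref{Rev}. We then deduce a symmetry of the chord measure, which will be needed for the packings.

\subsection{Growth processes}
For $\psi\in\U$, the function $\log(z/\psi(z))$ has nonnegative real part and equals $\delta(\psi)$ at $0$. Hence
\begin{equation}\label{close}
|\psi(z)-z|\le C_r\,\delta(\psi),\qquad |z|\le r<1.
\end{equation}
Each $\psi$ maps $r\D$ into itself and contracts the hyperbolic metric. So we have the following {\it stability} property: deleting some factors from a composition $\psi_1\circ\dots\circ\psi_n$ changes it on $r\D$ by at most $C_r$ times the sum of their values of $\delta$.

Let $\Pi$ be a rotation invariant measure on $\U$ with $\int(\delta\wedge1)d\Pi<\infty$. Take a Poisson point process with intensity $dt\otimes\Pi$, and compose in chronological order the points up to time $t$ that have $\delta>\eps$. By stability, these maps converge as $\eps\to0$ to a c\`adl\`ag process $\psi_t\in\U$. We call $\phi\circ\psi_t(\D)$ the (inward) $\Pi$-process started from $\phi(\D)$, and we denote the law of $\psi_t$ by $T^\Pi_t$. Passing to the limit from the compound Poisson case, we see that $T^\Pi_t=e^{tG}$ on $V$, where
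$$Gv(\phi)=\int\big(v(\phi\circ\psi)-v(\phi)\big)\Pi(d\psi).$$

Every rotation invariant measure $P$ on $\U$ defines a kernel on domains containing $0$. Conjugating by $1/z$ gives an outward kernel $P^o$ on domains containing $\infty$. We say that $P$ is {\it self-dual} if the following two measures on pairs $(E,D)$ agree:
\begin{equation}\label{dual}
\mu^0(d\gamma)P(\intt\gamma,dD)\ \mbox{ with }E=\ext\gamma,\qquad \mu^0(d\gamma')P^o(\ext\gamma',dE)\ \mbox{ with }D=\intt\gamma'.
\end{equation}
In that case $E$ and $D$ are Jordan domains almost everywhere.

Let $\nu_0$ be the restriction of $\nu$ to $\{0\in F_\eta\}$. We view it as a measure on $\U$ through $F_\eta$. If $\diam\eta$ is small and $0\in F_\eta$, then $B_\eta$ is the small side, and $\delta\le C(\diam\eta)^2$. Since $s>1$, Lemma \ref{est}(i) gives
\begin{equation}\label{levy}
\int\big((\diam\eta)^2\wedge1\big)\,\nu_0(d\eta)<\infty.
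\end{equation}
The {\it chord growth} is the $\nu_0$-process. We write $T_t$ for $T_t^{\nu_0}$ and $G$ for its generator.

\subsection{A commutation relation}
For a function $f$ on $(0,\infty)$, let $K_f$ be the measure $f(\modd(\TT,\gamma))\mu_\D(d\gamma)$ on the loops that surround $0$. We view it as a measure on $\U$ through $\intt\gamma$. It is finite if $f$ is bounded with compact support. Indeed, the relevant loops lie in a compact subset of $\D$ and have diameters bounded below. So they have finite $\mu^0$-mass, and $m^*(\gamma,\TT)$ is bounded on them.

\begin{Lemma}\label{comm}
Finite measures of the form $K_f$ are self-dual, and they commute under composition.
\end{Lemma}
{\bf Proof.} By the conformal invariance of $(\mu_D)$, both measures in (\ref{dual}) equal
$$\one_{\{\gamma'\subset\intt\gamma\}}e^{\frac c2m^*(\gamma,\gamma')}f(\modd(\gamma,\gamma'))\,\mu^0(d\gamma)\mu^0(d\gamma').$$
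If $\gamma$ separates $\gamma'$ from $\TT$, then $m^*(\gamma,\TT)+m^*(\gamma',\gamma)=m^*(\gamma',\TT)+m^*(\gamma,\TT\cup\gamma')$. So $K_fK_g$ has density
$$\int f(\modd(\TT,\gamma))\,g(\modd(\gamma,\gamma'))\,\mu_\Omega(d\gamma)$$
with respect to $\mu_\D(d\gamma')$. Here $\Omega$ is the annulus between $\TT$ and $\gamma'$, and the integral is over its non-contractible loops. A conformal automorphism of $\Omega$ exchanges the two boundary components. So the density is symmetric in $f$ and $g$. $\Box$

\begin{Proposition}\label{gen}
For $f\in C_c^1((0,\infty))$, there is a function $Lf$ such that $K_{Lf}$ is a finite signed measure and $GK_f=K_{Lf}$ on $V$.
\end{Proposition}
{\bf Proof.} For a loop $\gamma\subset\D$ surrounding $0$, put $A=\lin{\intt\gamma}$, $p=\modd(\TT,\gamma)$, and
$$H(\eta,\gamma)=\one_{\{A\subset F_\eta\}}\,e^{\frac c2m_\D(\eta,A)}f(\modd(\pa F_\eta,\gamma)).$$
Then $K_f(F_\eta,d\gamma)=H(\eta,\gamma)\mu_\D(d\gamma)$. In particular, $\int|H(\eta,\gamma)|\mu_\D(d\gamma)$ does not depend on $\eta$.

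Suppose $\diam\eta=r$ is small. Then $B_\eta$ lies in a half-disc of radius $Cr$, which has capacity $O(r^2)$. Removing it changes the modulus by $O(r^2)$, and $m_\D(\eta,A)=O(r^2)$ by \cite{LW}. These bounds are uniform for $p$ in compact sets. So $|H(\eta,\gamma)-f(p)|\le Cr^2$, and the difference vanishes for $p$ outside a fixed compact set. By (\ref{levy}) and Fubini's theorem,
$$GK_fv(\phi)=\int h(\gamma)\,v(\phi\circ\phi_{\intt\gamma})\,\mu_\D(d\gamma),\qquad h(\gamma):=\int\big(H(\eta,\gamma)-f(p)\big)\nu_0(d\eta),$$
and $h$ is $\mu_\D$-integrable. It remains to show that $h(\gamma)$ depends only on $p$. Let $\gamma'$ be another loop with the same modulus. Let $g:\D\sem A\to\D\sem A'$ be a conformal map that preserves $\TT$.

We first show that $g$ maps $H(\eta,\gamma)\nu(d\eta)$ to $H(\eta,\gamma')\nu(d\eta)$. Let $\ell$ be a simple arc from $A$ to $\TT$. On the chords whose closed bigon avoids $A\cup\ell$, Lemma \ref{restr}(i) gives
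$$e^{\frac c2m_\D(\eta,A)}\nu=e^{-\frac c2m_{\D\sem A}(\eta,\ell)}\nu_{\D\sem(A\cup\ell)}.$$
The right side is conformally invariant, and countably many arcs $\ell$ cover all the relevant chords. This proves the claim.

Now compute $h(\gamma)$ and $h(\gamma')$ by keeping only the bases of length greater than $\eps$, and letting $\eps\to0$. The terms with $f(p)$ are the same for the two loops. So
$$h(\gamma)-h(\gamma')=\lim_{\eps\to0}\int H(\eta,\gamma)\big(\one_{\{|{\rm base}|>\eps\}}-\one_{\{|g({\rm base})|>\eps\}}\big)\nu(d\eta).$$
Use angular coordinates on $\TT$, where $g$ is analytic. The integrand vanishes unless $v-u$ lies between $\eps$ and $\eps_u:=g^{-1}(g(u)+\eps)-u$. For fixed $\gamma$ the function $H$ is bounded, because $f$ has compact support. So Lemma \ref{est}(i) shows that its $P^{u,v}$-mean is $f(p)+O(\eps^s)$ for such $u,v$. The density of the endpoints is $(v-u)^{-2}+O(1)$. The integral therefore equals
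$$f(p)\int_0^{2\pi}\Big(\frac1\eps-\frac1{\eps_u}\Big)du+O(\eps^{s-1}),\qquad\mbox{where}\quad\frac1{\eps_u}=\frac{g'(u)}\eps+\frac{g''(u)}{2g'(u)}+O(\eps).$$
Since $\int_0^{2\pi}g'=2\pi$ and $\int_0^{2\pi}g''/g'=0$, the limit is $0$. $\Box$

\subsection{Proof of Theorem \ref{Rev}}
It suffices to show that each $T_t$ is self-dual. For a pair $(E,D)$ of disjoint domains containing $\infty$ and $0$, let $\phi^*$ and $\phi$ be the normalized maps onto $1/E$ and $D$. For $u,v\in V$, the product $u(\phi^*)v(\phi)$ is invariant under dilations of the pair. It is bounded, because $(\phi^*)'(0)\phi'(0)\le 16$ by Koebe's theorem. Let $\langle u,v\rangle$ be its integral under $\mu^0$ per unit scale, with $(E,D)=(\ext\gamma,\intt\gamma)$.

By Lemma \ref{comm}, $K_f$ and $K_{Lf}$ commute and are symmetric for this bilinear form. Choose $f\ge0$ with $K_f\ne0$. By Lemma \ref{tri} and Proposition \ref{gen}, $G=K_{Lf}K_f^{-1}$ on $V$. So $G$ is symmetric, and so is $T_t=e^{tG}$. That is,
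$$\langle u,T_tv\rangle=\langle T_tu,v\rangle.$$
The two sides are the integrals of $u(\phi^*)v(\phi)$ under the two measures in (\ref{dual}) for $P=T_t$, taken per unit scale. As $V$, $u$ and $v$ vary, these bounded functions span an algebra that is closed under conjugation and separates the pairs modulo dilations. So the two finite measures per unit scale agree, and $T_t$ is self-dual. $\Box$

\subsection{The jumps}
Suppose that $\Pi$ is carried by Jordan domains and that every $T^\Pi_t$ is self-dual. Sample $\gamma_0$ from $\mu^0$. Run the inward process from it for $t\ge0$, and an independent outward process for $t\le0$. By self-duality, this defines a stationary $\sigma$-finite law $\PP^\Pi$ on $(\gamma_t)$. The domains $\intt\gamma_t$, $t\in\Q$, extend to an inward $\Pi$-process $(D_t)_{t\in\R}$. The domains $\ext\gamma_{-t}$ extend to an outward $\Pi$-process.

\begin{Proposition}\label{jumps}
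Almost everywhere, the inward process jumps at time $t$ from $\intt\gamma$ to $\intt\gamma'$ if and only if the outward process jumps at time $-t$ from $\ext\gamma'$ to $\ext\gamma$. All jumps have this form, and $\Pi$ is self-dual.
\end{Proposition}
{\bf Proof.} Consider the property that $D_{t-}$ is a Jordan domain with exterior $\bigcup_{q<t}\ext\gamma_q$, where $q$ is rational. It holds almost everywhere for each fixed $t$, and it is predictable. By the compensation formula, it holds at all jump times. At such a time $D_t$ is also a Jordan domain, since the uniformizing map of $D_{t-}$ extends to a homeomorphism of the closures.

We have $D_t=\bigcup_{q>t}D_q$. So the Carath\'eodory limit of $\ext\gamma_q$ as $q\downarrow t$ is $D_t^*$. Thus the outward process jumps at time $-t$ from $D_t^*$ to $D_{t-}^*$. The converse follows by symmetry. The intensities of the two families of jumps are $dt$ times the two measures in (\ref{dual}) for $P=\Pi$, so these measures agree. $\Box$

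\begin{Corollary}\label{theta}
The measure $\mu^\sharp(dC_0)\,\nu_{C_0^*}(d\eta)$ is invariant under the exchange of $C_0$ and $C_1:=F_\eta$.
\end{Corollary}
{\bf Proof.} On $\{\infty\in C_0,\ 0\in C_1\}$, the measure and its image under the exchange agree by the self-duality of $\nu_0$. Countably many M\"obius images of this event cover all configurations. $\Box$

\section{Random Apollonian Packings}\label{Packing}
A {\it packing} of a domain is a countable family of disjoint Jordan subdomains, called cells. The goal of this section is the following proposition.

\begin{Proposition}\label{J}
Let $\kappa\in(0,2]$. There is a $\sigma$-finite measure $J$ on packings of $\D$ with the following properties.
\begin{enumerate}[(J1)]
\item $J$ is invariant under the automorphisms of $\D$, so it defines a measure $J_D$ in every simply connected domain $D$.
\item Almost everywhere, some cell contains $0$. The law of this cell is $\Pi=\lambda\nu_0+\vartheta$, where $\lambda\in(0,\infty)$ and $\vartheta$ is finite and self-dual. Moreover, $\int\delta\,d\Pi<\infty$.
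\item Sample $(C,P)$ from $\mu^\sharp(dC)J_{C^*}(dP)$, and $C'$ from the counting measure on $P$. The law of $(P\cup\{C\},C,C')$ is invariant under the exchange of $C$ and $C'$.
\end{enumerate}
\end{Proposition}

For $\kappa\le2$, Lemma \ref{est}(i), Lemma \ref{est}(iii) and H\"older's inequality show that $\int\delta\,d\nu_0<\infty$.

Let $\kappa=2$. The chords are then SLE$_2$ curves. By their reversibility (\cite{chordal}), $\nu$ is invariant under the exchange of $B_\eta$ and $F_\eta$. Let $J$ be the law of $\{B_\eta,F_\eta\}$ under $\nu/2$. Then $\Pi=\nu_0$, and (J3) is Corollary \ref{theta}.

In the rest of this section we assume that $\kappa<2$. Then $a<0$ and $c<0$.

\subsection{Cutting corners}
Let $x$ be a boundary point of $D$ near which $\pa D$ is analytic. Define
$$\nu_D^x(d\eta)=\one_{\{x\in{\rm base}\}}Y(B_\eta;x)^a\,\nu_D(d\eta).$$
We regard $B_\eta$ as a triangle, whose corners are $x$ and the endpoints of $\eta$. By Lemma \ref{est}(ii), in $\D$ or $\HH$ we have
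\begin{equation}\label{dom}
\nu^x\le\iint P^{u,v}\,|u-v|^{a-2}|u-x|^{-a}|v-x|^{-a}\,|du|\,|dv|.
\end{equation}
Since $a<0$, the bases of length at most $r$ have total mass $O(r^{-a})$ as $r\to0$. For several points, put
$$\nu_D^{x_1,\dots,x_n}=\one_{\{\lin B_{\eta_j}\ {\rm disjoint}\}}\,e^{\frac c2m_D(\eta_1,\dots,\eta_n)}\prod_j\nu_D^{x_j}(d\eta_j).$$
A conformal change of coordinates multiplies this measure by a constant. By Lemma \ref{restr}(i), the chords may be sampled one after another in any order. Each is sampled in the cell left by the previous ones, with its base restricted to $\pa D$.

Since $c<0$, (\ref{dom}) shows that $\nu_\D^{x_1,x_2,x_3}$ is finite. Normalizing it gives a conformally invariant probability law $Q_T$ for each triangle $T$, i.e., for each Jordan domain with three marked boundary points. A sample of $Q_T$ divides $T$ into three triangles and one {\it inscribed cell}, which shares an arc with each side of $T$. To {\it fill} $T$ is to repeat this operation independently in all the triangles that appear. The inscribed cells then form a packing of $T$.

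The measure $\sigma=\nu_\HH^{0,\infty}$ is invariant under dilations and under $z\mapsto-1/z$. So it defines a measure $\sigma_B$ in each bigon $B$, which does not depend on the order of the two corners. A sample of $\sigma_B$ divides $B$ into two triangles and one cell.

The measure $\sigma$ has finite mass per unit scale. To see this, let $u'<0<v'$ be the endpoints of the chord that cuts off $\infty$, and let $r=v'-u'$. Their density is at most $r^{a-2}$, and the other chord has mass at most $Cr^{-a}$. So the law of $r$ is at most $C\,dr/r$.

\subsection{A symmetry of two chords}
Define a measure on pairs of cells in $D$ by
$$\Xi_D(dF_1,dF_2)=\nu_D(d\eta)\,\sigma_{B_\eta}(dF_2),\qquad F_1=F_\eta.$$
The two cells share an arc with each other, and $F_j$ shares an arc $I_j$ with $\pa D$. The rest of $D$ consists of two triangles. Let $\eta_j$ be the crosscut that bounds $F_j$.

\begin{Lemma}\label{flip}
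$\Xi_D$ is invariant under the exchange of $F_1$ and $F_2$.
\end{Lemma}
{\bf Proof.} Let $\Xi'_D$ be the image of $\Xi_D$ under the exchange. We may take $D=\D$.

{\it Step 1. The pair $I=(I_1,I_2)$ has the same $\sigma$-finite law under $\Xi_D$ and $\Xi'_D$.} Given $\eta_1$, the scale invariance of $\sigma$ shows that a specified endpoint $y$ of $I_2$ has intensity $C\,Y(B_{\eta_1};y)|dy|$. By Lemma \ref{est}(ii), the law of $I$ is $\sigma$-finite. It is M\"obius invariant, so it is a mixture of Haar measures on the orbits of ${\rm Aut}(\D)$. Any two disjoint arcs are exchanged by an automorphism of $\D$. So on each orbit the exchange is a right translation. It preserves the Haar measure, since the group is unimodular.

{\it Step 2. Restriction.} Let $A_1,A_2$ be disjoint hulls. Consider the configurations in which $A_j$ lies in $F_j$ and stays away from $\eta_j$. We claim that on these,
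\begin{equation}\label{Xi}
\Xi_{D\sem(A_1\cup A_2)}=e^{\frac c2m_D(\eta_1\cup\eta_2,A_1\cup A_2)}\,\Xi_D.
\end{equation}
We may remove the hulls one at a time. For $A_1$, the claim is Lemma \ref{restr}(i), since the bigon $B=B_{\eta_1}$ does not change.

For $A_2$, Lemma \ref{restr}(ii) gives the factor $q^ae^{\frac c2m_D(\eta_1,A_2)}$ for the first chord. Map $B$ onto $\HH$ with corners $0$ and $\infty$. Let $g:\HH\sem A_2\to\HH$ be conformal with $g(0)=0$ and $g(z)\sim z$ at $\infty$. Then $q=g'(0)$. In the coordinate $g$, the value of $Y$ at $0$ is divided by $q$, and the value at $\infty$ is unchanged. By Lemma \ref{restr}(i), $\sigma_{B\sem A_2}=q^{-a}e^{\frac c2m_B(\eta_2,A_2)}\sigma_B$. The powers of $q$ cancel, and (\ref{Xi}) follows. Since (\ref{Xi}) is symmetric in the two indices, it also holds for $\Xi'$.

{\it Step 3. Test chords.} Let $x_j$ be the midpoint of $I_j$. Given the two cells, sample a chord $\zeta_j$ in $F_j$ from $Y(B_{\zeta_j};x_j)^{-1}\nu_{F_j}(d\zeta_j)$, restricted to bases that lie in $I_j$ and contain $x_j$. We have
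$$m_\D(\zeta_1,\eta_1)+m_\D(\zeta_2,\eta_2)=m_\D(\zeta_1,\zeta_2)+m_\D(\eta_1\cup\eta_2,\zeta_1\cup\zeta_2).$$
By Lemma \ref{restr}(i) and (\ref{Xi}), the joint measure is
$$e^{\frac c2m_\D(\zeta_1,\zeta_2)}\prod_{j=1,2}Y(B_{\zeta_j};x_j)^{-1}\nu(d\zeta_j)\ \Xi_{D'}(dF_1,dF_2),$$
restricted to the above condition on the bases. Here $D'$ is the domain between $\zeta_1$ and $\zeta_2$. The same formula holds for $\Xi'$. By Step 1 applied in $D'$, the law of $(I,\zeta_1,\zeta_2)$ is the same in the two cases.

{\it Step 4. Removing the test chords.} Disintegrate with respect to $I$. By Step 1, the conditional laws are probability measures. Let $f_j:\HH\to F_j$ be conformal and take $(0,\infty)$ to $I_j$ and $1$ to $x_j$. The measure of $\zeta_j$ is $|f_j'(1)|$ times the image under $f_j$ of a fixed measure on chords $\zeta$ in $\HH$ with endpoints $0<u<1<v$. This fixed measure is finite, since $Y(B_\zeta;1)^{-1}\le1-u$.

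Let $g:\HH\to B_\zeta$ take $(0,\infty)$ to the base and fix $1$. Then $\zeta_j$ determines $f_j\circ g$. Extend $f_j$ and $g$ by reflection across $(0,\infty)$. After composing with fixed conformal maps that depend only on $I$, we may regard them as elements of $\U$.

Thus we have two finite measures on pairs $(f_1,f_2)\in\U^2$, namely the two conditional laws weighted by $|f_1'(1)f_2'(1)|$. They become equal when each coordinate is composed with an independent sample of a fixed finite measure on $\U$. By Lemma \ref{tri} in each coordinate, they have the same polynomial moments. The coefficients are bounded, so the measures are equal. $\Box$

\subsection{Re-rooting}
Sample $(C_0,C_1,C_2)$ from $\mu^\sharp(dC_0)\,\Xi_{C_0^*}(dC_1,dC_2)$, and fill the two triangles. We get a packing of the sphere with the combinatorics of an Apollonian circle packing. Two cells are {\it adjacent} if they share an arc. The packing is rooted at an ordered triple of mutually adjacent cells.

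Map the bigon between $C_0$ and $C_1$ onto $\HH$, with $(0,\infty)$ on the side of $C_0$. Let $C_3$ be the cell inscribed in the triangle at $\infty$. Let $R$ be the move that replaces the root $(C_0,C_1,C_2)$ by $(C_0,C_1,C_3)$.

\begin{Lemma}\label{reroot}
The measure on rooted packings is invariant under $R$ and under the permutations of $(C_0,C_1,C_2)$. The invariance under $R$ holds given $(C_0,C_1)$, and the invariance under the exchange of $C_1$ and $C_2$ holds given $C_0$.
\end{Lemma}
{\bf Proof.} The exchange of $C_0$ and $C_1$ is Corollary \ref{theta}, because $\sigma_B$ depends only on the bigon $B$. The exchange of $C_1$ and $C_2$ is Lemma \ref{flip}.

For $R$, we compute the law of $(C_2,C_3)$ in $\HH$. Let $e$ and $e'$ be the chords of $\sigma$ that cut off $0$ and $\infty$. Put $F=F_{e'}$ and $T=B_{e'}$. The law is
$$\one_{\{\infty\in{\rm base}\}}\,Y(T;\infty)^a\,\nu_\HH(de')\,\nu_F^0(de)\,Q_T.$$
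To write $Q_T$, uniformize $T$ by the map $\psi$ that takes the base of $e'$ to $(0,\infty)$ and $\infty$ to $1$. Then $Q_T$ is a fixed constant times $\nu_\HH^{0,\infty,1}$. Its first two chords are a sample of $\sigma_T$, where $T$ is viewed as the bigon of $e'$. Call the resulting cell $F'$.

We have $|\psi'(\infty)|=Y(T;\infty)$. So the factor $Y(T;\infty)^a$ converts the weight of the third chord $k$ to the original coordinate. Hence the law is a constant times
$$\Xi_\HH(dF,dF')\,\nu_F^0(de)\,\nu_{F'}^\infty(dk),$$
restricted to the event that $0$ and the base of $e$ lie in the shared arc of $F$, while $\infty$ and the base of $k$ lie in the shared arc of $F'$.

By Lemma \ref{flip}, this measure is unchanged if we apply $z\mapsto-1/z$ and exchange the two cells. So it is also the law obtained by first sampling $C_3$ from $\sigma$, and then inscribing $C_2$ in the triangle at $0$. In both descriptions the remaining triangles are filled independently. This proves the invariance under $R$. $\Box$

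\vskip 3mm
These moves act transitively on the ordered triples. The moves that fix $C_0$ act transitively on the triples that start with $C_0$. We define $J$ by filling the triangles of $\Xi_\D$ and unrooting. Then (J1) is clear.

Let $\cal P$ be the measure on packings of the sphere obtained by unrooting completely. Then $\mu^\sharp(dC)J_{C^*}$ is the sum of $\cal P$ over the choices of one cell, because the two measures agree after summing over the choices of $(C_1,C_2)$. This proves (J3).

\subsection{Some estimates}
Let $T$ be a triangle whose two sides at the corner $x$ form an analytic arc. Let $T_1$ be the triangle at $x$ produced by $Q_T$, and put $X=Y(T_1;x)/Y(T;x)>1$. The law of $X$ does not depend on $T$. The argument for (\ref{dom}), with $a+\theta$ in place of $a$, shows that $\EE X^\theta<\infty$ for $0<\theta<-a$.

Consider now the filled measure $\sigma$ in $\HH$. The cells adjacent to both sides form one orbit of $R$, indexed by $\Z$. Let $T_n$ be the triangle at $\infty$ cut off by the $n$-th cell, and let $Y_n=Y(T_n;\infty)$. The ratios $Y_{n+1}/Y_n$, $n\ge0$, are independent copies of $X$. By the invariance under $R$ and dilations, the same holds for all $n\in\Z$ under the normalized measure per unit scale. So $Y_n$ increases from $0$ to $\infty$.

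We may therefore unroot with the weight $\one_{\{Y_0<y\le Y_1\}}$, for any $y>0$. The result is a measure $\lambda\Lambda$, where $\Lambda$ is a probability law on packings of the bigon. The constant $\lambda$ is $\EE\log X$ times the mass of $\sigma$ per unit scale, so $\lambda\in(0,\infty)$. Under $\Lambda$, the first triangle with $Y_n\ge y$ is filled by the usual recursion. By the definition of $J$,
\begin{equation}\label{adj}
\mbox{$J$, summed over the cells $F_\eta$ adjacent to $\TT$, equals }\ \lambda\,\nu(d\eta)\,\Lambda_{B_\eta}.
\end{equation}

Let $z$ be an interior point of a triangle or bigon, or an interior point of one of its sides. We say that $z$ is {\it captured} if it lies in a cell, or in an open arc that a cell shares with that side. The {\it size} of a piece $P$ at $z$ is $\CR(z;P)$ in the first case. In the second case it is $1/Y(P;z)$, taken for the side or shared arc that contains $z$. The {\it loss} from $P$ to a smaller piece is the logarithm of the ratio of their sizes. It is additive and conformally invariant.

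\begin{Lemma}\label{capture}
There are $\theta>0$ and $C<\infty$ such that the following holds for every $z$, both in a filled triangle and under $\Lambda$. Almost surely $z$ is captured, and the total loss $\Delta$ satisfies $\EE e^{\theta\Delta}\le C$.
\end{Lemma}
{\bf Proof.} {\it Step 1. One subdivision.} We show that the loss in one subdivision has an exponential tail, uniformly in $z$. Take $T=\D$ with corners $x_1,x_2,x_3$. Each chord $\eta_j$ has a law bounded by a constant times (\ref{dom}).

If $z\in\D$, Koebe's theorem bounds the loss by $C+\max_j\delta_z(\eta_j)$, and Lemma \ref{est}(iii) applies. If $z\in\TT$, let $r$ be its distance to the corners. The loss is at most $C+\log^+(r/\dist(z,\bigcup\eta_j))$. By (\ref{dom}), an endpoint of $\eta_j$ lies within distance $tr$ of $z$ with probability $O(t)$. Otherwise, by Lemma \ref{est}(i), $\eta_j$ comes within distance $t^2r$ of $z$ with probability $O(t^s)$.

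{\it Step 2. One attempt.} Map $T$ onto $\HH$ with corners $-1,1,\infty$. Choose the corner sent to $\infty$ so that $z$ is at distance at least a fixed constant from $\pm1$. If $z$ lies in a compact subset of $\lin\HH\sem\{\pm1\}$, the next subdivision captures it with probability bounded below. Indeed, with positive probability all three chords stay close to their corners.

Let $T=T_0\supset T_1\supset\cdots$ be the triangles at $\infty$, and put $S_n=Y(T_n;\infty)/Y(T_0;\infty)$. Let $g_n$ map $T_n$ onto $\HH$ with the same normalization of the corners. Standard estimates for hulls (\cite[Section 3.4]{Law}) give
$$\HH\sem T_n\subset\{|w|\le CS_n\},\qquad |g_n(w)-w/S_n|\le C.$$
So there is $L_0$ with the following property. If $S_n\le|z|/L_0$, then $z$ still belongs to $T_n$ or its side, the loss so far is at most $C$, and $2\le|g_n(z)|\le|z|/S_n+C$.

The process $\log S_n$ is an increasing random walk with finite mean, so its overshoots are tight. Choose $L>L_0$ such that, for every $y\ge1$, the first value of $S_n$ above $y$ is at most $yL/L_0$ with probability at least $1/2$.

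If $|z|\le L$, an {\it attempt} consists of one subdivision. Otherwise, it consists of subdividing until the first $n$ with $S_n>y:=|z|/L$, and then subdividing once more the triangle that contains $z$, if there is one. By the above, an attempt captures $z$ with probability at least some $p_0>0$.

Let $\Delta_k$ be the loss at step $k$. By Step 1, the tail of $X$ and the Cauchy--Schwarz inequality, there are $\theta_1,\theta_2>0$ such that
$$\sum_k\EE\big[\one_{\{S_{k-1}\le y<S_k\}}e^{\theta_1\Delta_k}\big]\le C\sum_k\EE\big[\one_{\{S_{k-1}\le y\}}(S_{k-1}/y)^{\theta_2}\big]\le C.$$
The last bound holds because the renewal measure of $\log S_n$ is bounded on unit intervals. The loss before step $n$ is bounded, and Step 1 controls the last step. So the loss $\Delta'$ in one attempt satisfies $\EE e^{\theta_1\Delta'}\le C$.

{\it Step 3. Iteration.} By H\"older's inequality, for small $\theta$ the expectation of $e^{\theta\Delta'}$ on the event of failure is at most a constant less than $1$. Summing over successive attempts proves the lemma for triangles.

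Under $\Lambda$, consider the first triangle with $Y_n\ge y$. As $y\to0$, it eventually contains $z$, and the loss from the bigon to it tends to $0$. Fatou's lemma finishes the proof. $\Box$

\subsection{Proof of Proposition \ref{J}}
Only (J2) remains. By (\ref{adj}) and Lemma \ref{capture}, almost everywhere $0$ lies in a cell, and the shared arcs of the cells adjacent to $\TT$ have total length $2\pi$. By (\ref{adj}), the part of $\Pi$ on which the cell of $0$ is adjacent to $\TT$ is $\lambda\nu_0$. Let $\vartheta$ be the remaining part. It is self-dual by (J3), since adjacency is a symmetric relation. We must show that $\int(1+\delta)d\vartheta<\infty$.

Under $P^{u,v}\otimes\Lambda_{B_\eta}$, the loss $\delta$ of $0$ from $\D$ to its cell has bounded moments of every order, uniformly in $u,v$. This follows from Lemma \ref{est}(iii) and Lemma \ref{capture}. Let $\cal E$ be the event that all shared arcs are shorter than $\pi$. On $\cal E$ we count each adjacent cell with the weight $|I_\eta|/2\pi$. By (\ref{adj}),
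$$\int(1+\delta)\,d\vartheta\le\lambda\int\one_{\{|I_\eta|\ge\pi,\ 0\in B_\eta\}}\EE[1+\delta]\,\nu(d\eta)+\frac\lambda{2\pi}\int\one_{\{|I_\eta|<\pi\}}|I_\eta|\,\EE[(1+\delta)\one_{\cal E}]\,\nu(d\eta).$$

In the first integral, a base of length $\eps$ gives $0\in B_\eta$ with probability $O(\eps^s)$. Since $s>1$, the integral is finite by H\"older's inequality.

In the second integral, let $|I_\eta|=\eps$, and let $x$ be the midpoint of the base. Except with probability $O(\eps^{s/2})$, we have $\diam\eta\le\eps^{1/2}$, and hence $Y(B_\eta;x)\le C\eps^{1/2}$. On $\cal E$, the cell that captures $x$ has a shared arc shorter than $\pi$. So its value of $Y$ at $x$ is bounded below, and the loss of $x$ is at least $\frac12\log(1/\eps)-C$. By Lemma \ref{capture}, $\PP[{\cal E}]\le C\eps^{\theta'}$ for some $\theta'>0$. By the Cauchy--Schwarz inequality, the integral is at most $C\int_0^\pi\eps^{-1+\theta'/2}d\eps<\infty$. $\Box$

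\section{The Ensemble}\label{Ensemble}
Fix $\kappa\in(0,2]$, and let $J$ and $\Pi$ be as in Proposition \ref{J}. We first construct $\Gamma_D$, and then $\Gamma$.

\subsection{Independence of the target}
The {\it branch} in $D$ toward $z$ is the $\Pi$-process $(D_t)$ with $z$ as the origin, generated by a Poisson point process of packings with intensity $dt\otimes J$. At a jump, $D_{t-}$ is divided by a packing, and $D_t$ is the cell that contains $z$. The other cells are called {\it side cells}.

\begin{Lemma}\label{target}
Let ${\cal Z}\subset D$ be a finite set with at least two points, and let $z\in\cal Z$. Almost surely, the first time $\tau$ at which $D_t$ fails to contain $\cal Z$ is a jump time, and each point of $\cal Z$ lies in a cell of the packing at time $\tau$. The law of the domains before $\tau$ and the packings up to $\tau$ does not depend on $z$.
\end{Lemma}
{\bf Proof.} Let $w\in{\cal Z}\sem\{z\}$, and let $\tau_w$ be the first time that $w\notin D_t$. It is finite because $\CR(z;D_t)\to0$. For $t<\tau_w$, let $d_t$ be the hyperbolic distance between $z$ and $w$ in $D_t$.

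Suppose the distance is at most $r$, and the domain is decreased with a sufficiently small loss at $z$. By (\ref{close}), the increase of the distance and the loss at $w$ are then at most $C_r$ times the loss at $z$. The total loss at $z$ is a pure jump process. So $d_t$ and $\log\CR(w;D_t)$ are pure jump processes on compact subsets of $[0,\tau_w)$.

We claim that $d_t$ is bounded on $[0,\tau_w)$. Divide the geodesic from $z$ to $w$ into pieces of length at most $1$, and apply the above estimate to each piece. By (J1) and (J2), the sum of the truncated jumps $(d_t-d_{t-})\wedge1$ has compensator at most $C\int(1+d_t)dt$.

On the other hand, let $k(d)$ be the $J$-mass of the packings that separate two points at distance $d$. We have $d\le C(1+k(d))$. To see this, put the two points on the middle line of a strip. Consider the chords that cross the strip with both endpoints in a given unit window, and that stay within a large fixed distance of this window. They have positive $\nu$-mass, different windows give disjoint sets, and $\Pi\ge\lambda\nu_0$.

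At most one jump separates $z$ from $w$, so $\EE\int_0^{\tau_w}k(d_t)dt\le1$. Hence $\int_0^{\tau_w}(1+d_t)dt<\infty$ almost surely. So the truncated jumps are summable, and the claim follows. Thus $w\in D_{\tau_w-}$, and $\tau_w$ is a jump time. By (J2), each point of $\cal Z$ lies in a cell at time $\tau$.

Now uniformize the domains at $w$ instead of $z$. This transforms each packing by a predictable automorphism of $\D$. By (J1), the new point process still has compensator $dt\otimes J$ up to time $\tau$. Since $\log\CR(w;D_t)$ is a pure jump process, stability shows that the new uniformizing maps are the compositions of their jumps. So up to time $\tau$, the process is a branch toward $w$. $\Box$

\vskip 3mm
Take a dense sequence $(z_n)$ in a Jordan domain $D$, and run the branch toward $z_1$. Inductively, $z_n$ lies in a side cell of the branches already constructed in which no branch has been started. Run an independent branch toward $z_n$ in that cell.

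On each branch, mark the times of an independent Poisson process of rate $1$. Let $\Gamma_D$ be the set of the boundaries $\pa D_t$ at the marked times. These curves are non-crossing. They are Jordan curves, because $T^\Pi_t$ is self-dual, as we check at the start of the next subsection.

By Lemma \ref{target}, the law of the marked tree spanned by finitely many targets does not depend on their order. Each loop surrounds points of any other dense sequence, and it lies on the branches toward them. Comparing two sequences with their union, we see that the law of $\Gamma_D$ does not depend on $(z_n)$. So it is conformally invariant. Moreover, for each $z\in D$, $\Gamma_D$ consists of the marked loops on the branch toward $z$, together with independent copies $\Gamma_C$ in the side cells $C$ of this branch.

\subsection{Proof of Theorem \ref{Main}}
Since $\vartheta$ is finite,
$$T^\Pi_t=e^{-|\vartheta|t}\sum_{n\ge0}\int_{t_0+\dots+t_n=t}T_{\lambda t_0}\,\vartheta\,T_{\lambda t_1}\cdots\vartheta\,T_{\lambda t_n}\ dt_1\cdots dt_n.$$
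Each factor is self-dual, by Theorem \ref{Rev} and (J2). Duality reverses the order of the factors, and this leaves the integral unchanged. So $T^\Pi_t$ is self-dual.

Consider the stationary law $\PP^\Pi$. Attach to each inward jump its packing, add the Poisson marks, and put an independent $\Gamma_C$ in each side cell. Given the process $(\gamma_t)$, the packings are independent. The packing at a jump from $\gamma$ to $\gamma'$ has the conditional law of the measure in (J3) given $C=\ext\gamma$ and $C'=\intt\gamma'$. By Proposition \ref{jumps} and (J3), attaching packings to the outward jumps gives the same side cells in law. So, given $\gamma_0$, the loops on its two sides form independent copies of $\Gamma_{\intt\gamma_0}$ and $\Gamma_{\ext\gamma_0}$.

Let $\xi_t=-\log\CR(0;D_t)$. The law of $\xi_0$ is $n_0$ times the Lebesgue measure, where $n_0$ is the mass of $\mu^0$ per unit scale. The increments of $\xi$ are those of a subordinator. So $\xi_t$ increases from $-\infty$ to $\infty$. If $\tau=\inf\{t:\xi_t\ge0\}$, then by (J2),
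$$N:=\PP^\Pi[0<\tau\le1]=\PP^\Pi[\xi_0<0\le\xi_1]=n_0\int\delta\,d\Pi\in(0,\infty).$$
Let $\Gamma$ be the set of all the loops, under the probability law $N^{-1}\PP^\Pi[\,\cdot\,;0<\tau\le1]$. The loops of $\Gamma$ that separate $0$ from $\infty$ are exactly the marked loops $\gamma_t$. By stationarity and the Mecke formula for the marks, (\ref{Palm}) holds for every $\Phi$ that is supported on such loops.

We now prove M\"obius invariance. Let $f$ be either $z\mapsto1/z$ or an affine map. In the first case, let $\cal L$ be the set of loops that separate $0$ from $\infty$. In the second case, let $\cal L$ be the set of loops that separate both $0$ and $f(0)$ from $\infty$.

The measure $\mu$ is M\"obius invariant, and the laws of the $\Gamma_D$ are conformally invariant. So both $\Gamma$ and $f(\Gamma)$ satisfy (\ref{Palm}) for $\Phi$ supported on $\cal L$. Almost surely both families contain loops of $\cal L$, because $\xi_t\to-\infty$ as $t\to-\infty$. Take $\Phi$ to be a function of the whole family, multiplied by weights on its loops in $\cal L$ that sum to $1$. We find that $\Gamma$ and $f(\Gamma)$ have the same law. These maps generate the M\"obius group, so (i) holds.

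Finally, every loop separates some pair of points from a countable dense set. So (\ref{Palm}) extends to all loops by M\"obius invariance, and (ii) holds. $\Box$

\end{document}
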